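\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathtools}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[colorlinks, allcolors=blue]{hyperref}
\usepackage{fullpage}

\title{Nearly Linear Savings for $k$-SUM in Small Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\SUM}{\text{\textsf{SUM}}}
\newcommand{\problem}[1]{\text{\textsf{#1}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KL}{D_{\mathrm{KL}}}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\dep}{\operatorname{dep}}

\newtheorem{openproblem}{Open Problem}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Exhaustive search solves $k$-SUM on lists of $n$ integers in time $O(n^k)$ and logarithmic space. Meet-in-the-middle halves the exponent, but needs space $n^{\Omega(k)}$. In linear space, the dissection technique of Dinur, Dunkelman, Keller, and Shamir (CRYPTO 2012) and its worst-case versions lower the exponent by only about $\sqrt{2k}$.

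In this paper, we lower it by $k^{1-o(1)}$. For every $\varepsilon>0$ and every large enough $k$, we give a Monte Carlo algorithm that solves worst-case $k$-SUM in time $O(n^{k-k^{1-\varepsilon}})$ and space $\widetilde O(n)$. The same order of savings is attained in space $n^\alpha$, for any fixed $\alpha>0$.

The algorithm uses collision search, which normally fails when many tuples have the same sum. We overcome this by a decomposition theorem: apart from tuples that produce few distinct sums, the product of arbitrary lists can be efficiently covered by subproducts in which no sum is popular. Its proof rests on a Balog--Szemer\'edi--Gowers type lemma for many summands, which we obtain by entropy polarization.
\end{abstract}

\tableofcontents

\section{Overview}

This paper is about the time needed to solve $k$-\SUM{} with little memory. We use the formulation with $k$ lists, as in~\cite{BCKM24}. The input consists of sets $A_1,\dotsc,A_k$, each containing at most $n$ integers of absolute value $n^{O(1)}$. The question is whether $a_1+\dotsb+a_k=0$ for some $a_i\in A_i$.

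The number $k$ is a constant, and factors hidden in $O(\cdot)$ may depend on it. The notation $\widetilde O(\cdot)$ also hides polylogarithmic factors. Algorithms run on a word RAM, and the read-only input does not count towards their space. If the running time is $n^{k-s}$, we call $s$ the \emph{savings}.

\subsection{Known Results}

\subsubsection{Time Complexity}

The meet-in-the-middle method of Horowitz and Sahni~\cite{HS74} solves $k$-\SUM{} in time $\widetilde O(n^{\lceil k/2\rceil})$, and \problem{Subset Sum} on $n$ items in time $2^{n/2}n^{O(1)}$. These exponents were recently improved for $k=3$~\cite{AV26}, for all odd $k$~\cite{CIMY26}, and for \problem{Subset Sum}~\cite{LY26,Ope26b}. For large $k$, the savings remain about $k/2$, and achieving them takes space $n^{\Omega(k)}$.

\subsubsection{Space Complexity}

Schroeppel and Shamir~\cite{SS81} solve $4$-\SUM{} in time $\widetilde O(n^2)$ and space $\widetilde O(n)$. This gives savings $2$ in linear space for every $k\ge4$. Dinur, Dunkelman, Keller, and Shamir~\cite{DDKS12} generalized their algorithm to the \emph{dissection} technique, whose savings on random inputs are about $\sqrt{2k}$. Dissection was extended to the worst case by Austrin et al.~\cite{AKKM13} for \problem{Subset Sum} and by Wang~\cite{Wan14} for $k$-\SUM{}. Deterministic trade-offs were studied by Lincoln et al.~\cite{LVWW16}. The best published bound that we know of for large $k$ is due to Goldstein, Lewenstein, and Porat~\cite{GLP18}: time about $n^{k-\alpha\sqrt{2k}}$ in space $O(n^\alpha)$, for $0\le\alpha\le1$.

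For \problem{Subset Sum}, the space needed at time $2^{n/2}n^{O(1)}$ went down from $2^{n/4}$ to $2^{0.249999n}$ by Nederlof and W\k{e}grzycki~\cite{NW21}, to $2^{0.246n}$ by Belova, Chukhin, Kulikov, and Mihajlin~\cite{BCKM24}, and to $2^{n/5}$ in~\cite{Ope26a}. These results are specific to \problem{Subset Sum} and do not cover arbitrary lists.

\subsubsection{Collision Search}

Cycle finding detects a repeated entry in an array of length $s$ in time $\widetilde O(s^{3/2})$ and polylogarithmic space~\cite{BCM13,CJWW22}. Suppose that $k$ is even and that, within each half of the $k$ lists, all tuples have distinct sums. Then this solves $k$-\SUM{} in time $\widetilde O(n^{3k/4})$. When sums repeat, the search keeps finding collisions inside one half, and its advantage disappears.

Bansal, Garg, Nederlof, and Vyas~\cite{BGNV18} got around this for \problem{Subset Sum}. They use a dichotomy of Austrin et al.~\cite{AKKN16}: either no subset sum is very popular, or there are few distinct subset sums. The result is time $2^{0.86n}n^{O(1)}$ in polynomial space. The dichotomy is false for general lists, and their $k$-\SUM{} result is for random instances.

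\subsection{New Results}

\subsubsection{New Small-Space Algorithm for $k$-SUM}

Our main result raises the worst-case savings from order $\sqrt k$ to $k^{1-o(1)}$.

\begin{restatable}{theorem}{maintheorem}\label{thm:main}
For every $\varepsilon>0$, there is $k_0$ such that for every $k\ge k_0$, $k$-\SUM{} can be solved by a Monte Carlo algorithm with one-sided error in time $O(n^{k-k^{1-\varepsilon}})$ and space $\widetilde O(n)$.
\end{restatable}

Thus, up to a factor $k^{o(1)}$, linear space gives the same savings as the fastest known algorithms with unlimited space. No random oracle is used. Standard reductions extend the bound to other amounts of space.

\begin{restatable}{corollary}{tradeoff}\label{cor:tradeoff}
Let $\varepsilon$ and $k_0$ be as in Theorem~\ref{thm:main}. Then $k$-\SUM{} has Monte Carlo algorithms with
\begin{enumerate}
\item time $O(n^{k-\alpha k^{1-\varepsilon}})$ and space $\widetilde O(n^\alpha)$, for any constant $0<\alpha\le1$ and $k\ge k_0$;
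\item time $O(n^{k-a\lfloor k/a\rfloor^{1-\varepsilon}})$ and space $\widetilde O(n^a)$, for any integer $a\ge1$ and $k\ge ak_0$.
\end{enumerate}
\end{restatable}

In terms of the size $N=n^k$ of the search space, this says that for small $\sigma$, space $N^\sigma$ suffices for time about $N^{1-\sigma^{\varepsilon}}$. Dissection gives about $N^{1-\sqrt{2\sigma}}$.

The result is asymptotic in $k$. Our $k_0$ is very large, and we do not improve the bounds for small $k$ or for \problem{Subset Sum}. We also do not reach linear savings.

\begin{openproblem}
Is there $\gamma>0$ such that, for all large $k$, $k$-\SUM{} can be solved in time $O(n^{(1-\gamma)k})$ and space $\widetilde O(n)$? Can savings $k^{\Omega(1)}$ be achieved in polylogarithmic space?
\end{openproblem}

\subsubsection{Decomposition into Flat Boxes}

Theorem~\ref{thm:main} follows from a replacement for the dichotomy above. A \emph{box} is a product $B=B_1\times\dotsb\times B_m$ of sets, called its \emph{sides}. A box with \emph{weight} $w\ge|B|$ is \emph{$K$-flat} if every integer is the sum of at most $w/K$ of its tuples.

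\begin{restatable}{theorem}{decomposition}\label{thm:decomposition}
For every $0<\varepsilon<1$ and every large enough $m$, the following holds with $\kappa=m^{1-\varepsilon}$. There is a deterministic algorithm that, given sets $A_1,\dotsc,A_m$ of at most $n$ integers of absolute value $n^{O(1)}$, outputs one by one
\begin{itemize}
\item $n^\kappa$-flat boxes inside $A_1\times\dotsb\times A_m$ of total weight $O(n^m)$, and
\item $O(n^{m-\kappa})$ integers from $A_1+\dotsb+A_m$,
\end{itemize}
such that every tuple of $A_1\times\dotsb\times A_m$ lies in one of the boxes or sums to one of the integers. It runs in time $n^{O_\varepsilon(m\log m)}$ and space $\widetilde O(n)$.
\end{restatable}

Here is a toy example. Let each $A_i$ consist of $1,\dotsc,n/2$ and of $n/2$ generic numbers. There are $\Omega(n^m)$ distinct sums, and yet one value is the sum of an $\Omega(1/n)$ fraction of all tuples. So both branches of the dichotomy fail. Cutting each list into its two halves repairs this: a box with many generic sides is flat, and the other boxes have few distinct sums.

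To explain the general case, pretend that the lists lie in a vector space. Suppose we know that a list with many additive relations has a dense piece inside an affine subspace of low dimension. Remove such pieces until the remainder has few relations. Boxes made of remainders are flat. A box made of pieces may still be neither flat nor have few sums, so we repeat the process modulo the span of a few of its sides. Each repetition either produces a flat box or divides the dimension of most sides, modulo the span, by $m^{\Omega(\varepsilon)}$. After $O(1/\varepsilon)$ repetitions, few distinct sums are left.

Over the integers, subspaces are replaced by sets whose $J$-fold sumset is small, where $J$ is a large power of $m$. Lemma~\ref{lem:extract} finds such a subset in any list with many relations among $2R\le m$ elements. It belongs to the Balog--Szemer\'edi--Gowers family of statements; see~\cite[Section~2.6]{TV06} for the asymmetric version, \cite{BC11,FJX26} for higher-order versions, and~\cite{CL15,ABF23,JX23} for uses in the study of $3$-\SUM{}. We need the loss in the exponents to be at most an arbitrarily small power of $J$. We also need to work modulo another set and in small space. We therefore prove the lemma from scratch.

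The proof borrows several ideas. Passing to a sum of two copies of a random variable, or to a fibre of this sum, comes from Gowers, Green, Manners, and Tao~\cite{GGMT25}. Raghavan~\cite{Rag25} used these operations in arbitrary abelian groups to turn small doubling into slow growth of iterated sums. Our last step, selecting a subset by Kullback--Leibler divergence, is similar to a step in his proof. Analyzing a tree of sums and fibres by martingales is Ar\i kan's polarization method~\cite{Ari09}. The additional difficulty here is that the polarized variable may have far more entropy than the list, and it must stay tied to a dense part of the list.

\section{General Setting}

\subsection{Sets and Sums}

For subsets of an abelian group, $A\pm B=\{a\pm b\colon a\in A,\,b\in B\}$. By $jA$ we denote the sum of $j$ copies of $A$, with $0A=\{0\}$. A \emph{reference set} is a set $C$ with $0\in C=-C$. For such a set, $rC\subseteq r'C$ whenever $r\le r'$.

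We use Ruzsa's covering argument. If $X\subseteq A$ is maximal such that the translates $x+rC$, $x\in X$, are disjoint, then
\begin{equation}\label{eq:ruzsa}
A\subseteq X+2rC\quad\text{and}\quad |X|\le |A+rC|/|rC|.
\end{equation}

\subsection{Entropy}

Logarithms are binary. We write $H$ for Shannon entropy, $I$ for mutual information, and $\KL$ for Kullback--Leibler divergence. The sum of $j$ independent copies of a random variable $X$ is denoted by $X^{(j)}$.

For independent $N,X,Y$ in an abelian group, the Kaimanovich--Vershik inequality~\cite{KV83} states that
\begin{equation}\label{eq:kv}
0\le H(N+Y+X)-H(N+Y)\le H(N+X)-H(N).
\end{equation}
In particular, $j\mapsto H(N+X^{(j)})$ is nondecreasing and concave. Also, for independent $X,N$ and any distribution $\nu$,
\begin{equation}\label{eq:kl}
H(N+X)-H(N)=\E_{x\sim X}\,\KL(N+x\,\|\,N+X)\le\E_{x\sim X}\,\KL(N+x\,\|\,\nu).
\end{equation}

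\subsection{Element Distinctness}

\begin{theorem}[Chen, Jin, Williams, and Wu~\cite{CJWW22}]\label{thm:ed}
There is a bounded-error randomized algorithm that decides whether a read-only array of $s$ integers of $O(\log s)$ bits has two equal entries, in time $\widetilde O(s^{3/2})$ and polylogarithmic space. It needs only one-way access to its random bits.
\end{theorem}

Within the same bounds, one can find two equal entries, if they exist, with probability at least $2/3$. To do this, amplify the algorithm and use binary search for the shortest prefix with a repetition, replacing the entries outside the prefix by fresh distinct values. Then scan this prefix.

\subsection{Heavy Sets}

\begin{definition}\label{def:heavy}
Let $B\subseteq P$ be subsets of an abelian group, where $P$ is finite and nonempty, and let $C$ be a reference set. We say that $B$ is \emph{$(R,\delta)$-heavy in $P$ modulo $C$} if at least $2^{-R\delta}|P|^{2R}$ tuples $(b_1,\dotsc,b_{2R})\in B^{2R}$ satisfy
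\[b_1+\dotsb+b_R-b_{R+1}-\dotsb-b_{2R}\in RC.\]
\end{definition}

\begin{restatable}{lemma}{extraction}\label{lem:extract}
For every $\beta>0$, there is a positive integer $c=c(\beta)$ with the following property. Let $R,\delta,J,\Lambda$ be positive integers with $J\ge\max\{R,2\}$ and $\Lambda\ge cJ^\beta$, and let $G$ be an abelian group with $|G|\le2^{J\delta}$. If $B\subseteq G$ is $(R,\delta)$-heavy in $P$ modulo $C$, then there are $S\subseteq B$ and an integer $0\le r\le J^c$ such that
\[|S|\ge2^{-\Lambda\delta}|P|\quad\text{and}\quad |J(S-S)+rC|\le2^{\Lambda R\delta}|rC|.\]
If $G=\Z_p$ and $J$ is fixed, then such an $S$ can be found deterministically in time $O(p^{O_\beta(\log J)})$ and space $|P|\log^{O(1)}p$, using a membership oracle for $C$.
\end{restatable}

The proof is given in Section~\ref{sec:extract}.

\section{New Small-Space Algorithm}

\maintheorem*
\begin{proof}
Assume that $\varepsilon<1$ and that $n$ is large. Let
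\[m=\lfloor k/\log^2k\rfloor,\qquad \kappa=m^{1-\varepsilon/2},\qquad s=\lfloor n^{\kappa/2}/2\rfloor.\]
Call $A_1,\dotsc,A_m$ the left lists and $A_{m+1},\dotsc,A_{2m}$ the right lists. We apply Theorem~\ref{thm:decomposition}, with parameter $\varepsilon/2$, to each of the two families. Its output is never stored: we process it item by item and rerun the algorithm when needed. Empty boxes are skipped, so every weight is at least $n^\kappa$.

\begin{description}
\item[Stage 1: Listed sums.] For each integer $v$ listed for the left lists, check by exhaustive search whether the other $k-m$ lists have a tuple with sum $-v$. If so, accept. Do the same for the right lists.

\item[Stage 2: Flat boxes.] Go through all left boxes $B$, all right boxes $B'$, and all tuples of the last $k-2m$ lists. Let $w,w'$ be the weights of the two boxes, and let $u$ be the sum of the tuple.

Consider two implicit arrays. The first lists the sums of the tuples of $B$. The second lists the values $-u-v$, where $v$ runs over the sums of the tuples of $B'$. Pad them to lengths $2^{\lceil\log w\rceil}$ and $2^{\lceil\log w'\rceil}$ with dummy values that equal no other entry.

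Repeat the following trial $\lceil16ww'/s^2\rceil$ times. Independently for the two arrays, sample $s$ uniform and $3$-wise independent positions, by evaluating a random polynomial of degree at most two over a finite field. Search the $2s$ sampled entries for an equal pair using Theorem~\ref{thm:ed}. Accept if the pair found consists of equal entries from different arrays.
\end{description}

If neither stage accepts, reject. The algorithm accepts only if a solution exists. Now fix a solution. If its left or right part sums to a listed integer, Stage~1 accepts. Otherwise, these parts lie in some boxes $B$ and $B'$. Consider the trials for $B$, $B'$, and the correct $u$.

Condition on the event that the $a$-th sample from the first array is the position of the solution. The other samples are then uniform and pairwise independent. By flatness, any two samples have equal entries with probability at most $n^{-\kappa}$. So all $s$ entries are distinct with probability at least $1-s^2n^{-\kappa}/2\ge7/8$. For different $a$, the events that the $a$-th sample is the solution and all entries are distinct are disjoint. Hence, with probability at least $\frac78\cdot\frac{s}{2w}$, the sample contains the solution and has no repetitions.

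The same holds for the second array. If both events occur, an equal pair exists and every equal pair comes from different arrays. A trial therefore accepts with probability at least
\[\frac{7s}{16w}\cdot\frac{7s}{16w'}\cdot\frac23\ge\frac{s^2}{8ww'},\]
and some trial accepts with probability at least $1-e^{-2}>2/3$.

It remains to bound the resources. All runs of the decomposition take time $n^{O_\varepsilon(m\log m)}\le n^{k/2}$ for large $k$. Stage~1 takes time $\widetilde O(n^{k-\kappa})$. The sides of the current boxes are stored, so an array entry is computed in polylogarithmic time. The entries have $O(\log n)=O(\log s)$ bits. Thus, Stage~2 takes time
\[n^{k-2m}\sum_{B,B'}\frac{ww'}{s^2}\cdot\widetilde O(s^{3/2})=\widetilde O(n^k/\sqrt s)=\widetilde O(n^{k-\kappa/4}).\]
For large $k$, we have $\kappa/4\ge k^{1-\varepsilon}+1$, which gives the claimed time. At most two runs of the decomposition are in progress at any moment, so the space is $\widetilde O(n)$.
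\end{proof}

\tradeoff*
\begin{proof}
For the first claim, cut each list into blocks of size $\lceil n^\alpha\rceil$ and apply Theorem~\ref{thm:main} to each of the $O(n^{(1-\alpha)k})$ choices of one block per list. For the second, merge groups of $a$ lists into their sumsets to get $\lfloor k/a\rfloor$ lists of size at most $n^a$. Enumerate the tuples of the leftover lists, add the sum of each tuple to one of the merged lists, and apply Theorem~\ref{thm:main}.
\end{proof}

\section{Decomposition into Flat Boxes}

\decomposition*

Throughout this section, $m$ is large in terms of $\varepsilon$, and $n$ is large in terms of $m$ and the exponent in the bound $n^{O(1)}$. We may assume that the lists are nonempty.

\subsection{Setting the Parameters}

The algorithm has $\rho=\lceil3/\varepsilon\rceil+2$ levels. Put $e_\rho=\rho+3$, and for $\tau=\rho,\dotsc,1$ define
\[\beta_\tau=\frac1{2e_\tau},\qquad c_\tau=c(\beta_\tau),\qquad e_{\tau-1}=(c_\tau+1)e_\tau,\]
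where $c(\cdot)$ comes from Lemma~\ref{lem:extract}. These numbers depend only on $\varepsilon$. Let $\Lambda$ be the largest integer with $2(\rho+1)\Lambda^{\rho-1}\le m$, and let
\[M=\Lambda^{\rho-1},\qquad q_\tau=\Lambda^{\tau-1},\qquad R_\tau=M/q_\tau,\qquad J_\tau=\Lambda^{e_\tau},\qquad \delta=\lceil\Lambda^{-3}\log n\rceil.\]
Since $\Lambda=\Theta_\varepsilon(m^{1/(\rho-1)})$ and $3/(\rho-1)<\varepsilon$, for all $1\le\tau\le\rho$ we have
\begin{gather}
c_\tau J_\tau^{\beta_\tau}=c_\tau\sqrt\Lambda\le\Lambda,\qquad 4M\le J_\tau,\qquad n^{2m+1}\le2^{J_\tau\delta},\label{eq:par1}\\
\kappa\le M/\Lambda^3,\qquad n^\kappa\le2^{M\delta},\qquad 2^{2(\rho+1)^2\Lambda^2M\delta}=O(n^{M/2}).\label{eq:par2}
\end{gather}

\subsection{Algorithm}

First, find by exhaustive search a prime $p\le n^{2m+1}$ such that distinct elements of $A_1+\dotsb+A_m$ are distinct modulo $p$. It exists because there are at most $n^{2m}$ nonzero differences, each with $O(\log n)$ prime divisors. From now on, we view the lists as subsets of $G=\Z_p$. This does not change which tuples have equal sums.

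The algorithm traverses a tree of depth $\rho$ in depth-first order. A node consists of a box $P=P_1\times\dotsb\times P_m$, a set $\mathcal A\subseteq\{1,\dotsc,m\}$ of \emph{active} indices, and a reference set $C$. At the root, $P_i=A_i$, $C=\{0\}$, and $\mathcal A$ is any set of $2(\rho+1)M$ indices. A node of depth $\tau-1$, where $1\le\tau\le\rho$, is processed as follows.

\begin{description}
\item[Step 1: Splitting the sides.] For every $\mathcal I\subseteq\mathcal A$ with $|\mathcal I|<q_\tau$, let
\[C_{\mathcal I}=C+\sum_{i\in\mathcal I}(P_i-P_i).\]
For every such $\mathcal I$ and every $i\in\mathcal A\setminus\mathcal I$, start with $B=P_i$. While $B$ is $(R_\tau,\delta)$-heavy in $P_i$ modulo $C_{\mathcal I}$, remove from it a set $S$ given by Lemma~\ref{lem:extract} with parameters $\beta_\tau$, $J_\tau$, and $\Lambda$. The lemma applies by~\eqref{eq:par1}. Call the removed sets the \emph{$\mathcal I$-pieces} of $P_i$, and denote the final remainder by $B_{i,\mathcal I}$.

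\item[Step 2: Flat boxes.] Go through all sequences of $2M$ distinct active indices. Cut the sequence into $2R_\tau$ consecutive \emph{groups} of length $q_\tau$. For an index $i$ in the sequence, let $B_i=B_{i,\mathcal I}$, where $\mathcal I$ is the set of indices preceding $i$ in its group. For every other index, let $B_i=P_i$. Output the box $B_1\times\dotsb\times B_m$ with weight $|P|$.

\item[Step 3: Children.] Go through all $\mathcal I$ as in Step~1, all $\mathcal A'\subseteq\mathcal A\setminus\mathcal I$ of size $|\mathcal A|-2M$, and all choices of one $\mathcal I$-piece of $P_i$ for each $i\in\mathcal A'$. Each choice gives a child. In its box, the sides indexed by $\mathcal A'$ are replaced by the chosen pieces. Its active set is $\mathcal A'$, and its reference set is $C_{\mathcal I}$.
\end{description}

A node of depth $\rho$ is a \emph{leaf}; it has $2M$ active indices. At a leaf, the algorithm outputs each distinct integer sum of a tuple of its box once.

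Each side has at most $2^{\Lambda\delta}$ $\mathcal I$-pieces for a given $\mathcal I$. Moreover, by Lemma~\ref{lem:extract} and~\eqref{eq:ruzsa}, every active side $P_i$ of a node of depth $\tau\ge1$ with reference set $C$ satisfies
\begin{equation}\label{eq:active}
J_\tau(P_i-P_i)\subseteq X_i+2J_\tau^{c_\tau}C\quad\text{for some set $X_i$ with}\quad|X_i|\le2^{\Lambda R_\tau\delta}.
\end{equation}

\subsection{Correctness}

\begin{lemma}\label{lem:cover}
Every tuple of $A_1\times\dotsb\times A_m$ lies in an output box or in the box of a leaf.
\end{lemma}
\begin{proof}
Let $x$ be a tuple in the box of a node that is not a leaf. We show that $x$ lies in a box output by this node or in the box of a child.

Build a sequence of active indices greedily, one group after another. If $\mathcal I$ is the unfinished group, possibly empty, append any unused active index $i$ with $x_i\in B_{i,\mathcal I}$. If the sequence reaches length $2M$, then $x$ lies in the corresponding box of Step~2. Otherwise, the process stops with some unfinished group $\mathcal I$. More than $|\mathcal A|-2M$ active indices are then unused, and for each of them $x_i$ lies in an $\mathcal I$-piece. So $x$ lies in the box of a child.
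\end{proof}

\begin{lemma}\label{lem:flat}
Every output box is $n^\kappa$-flat, and their total weight is $O(n^m)$.
\end{lemma}
\begin{proof}
Consider a box output at depth $\tau-1$, and write $R=R_\tau$ and $q=q_\tau$. Let $\nu_i\colon G\to\mathbb R$ be the indicator function of $B_i$ divided by $|P_i|$. Let $\omega_i$ be the convolution of $R$ copies of $\nu_i$ and $R$ copies of $x\mapsto\nu_i(-x)$. With $\widehat\nu(\xi)=\sum_x\nu(x)e^{-2\pi\mathrm i\xi x/p}$, we have $|\widehat\nu_i|\le1$ and $\widehat\omega_i=|\widehat\nu_i|^{2R}$.

Fix a group $i_1,\dotsc,i_q$. Let $\Omega_a=\omega_{i_1}*\dotsb*\omega_{i_a}$, where $\Omega_0$ is the unit mass at zero. The Fourier transform of $\Omega_{a-1}$ is nonnegative, so $\Omega_{a-1}$ is largest at zero. It is supported on $RC_{\mathcal I}$, where $\mathcal I=\{i_1,\dotsc,i_{a-1}\}$. Since $B_{i_a}=B_{i_a,\mathcal I}$ is not heavy modulo $C_{\mathcal I}$,
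\[\Omega_a(0)=\sum_x\omega_{i_a}(x)\Omega_{a-1}(-x)\le\Omega_{a-1}(0)\sum_{x\in RC_{\mathcal I}}\omega_{i_a}(x)\le2^{-R\delta}\,\Omega_{a-1}(0).\]
Hence $\E_\xi\prod_{a\le q}|\widehat\nu_{i_a}(\xi)|^{2R}=\Omega_q(0)\le2^{-qR\delta}=2^{-M\delta}$. There are $2R$ groups, so H\"older's inequality gives, for every $v\in G$,
\[(\nu_1*\dotsb*\nu_m)(v)\le\E_\xi\prod_{i=1}^m|\widehat\nu_i(\xi)|\le\prod_{\text{groups}}\Bigl(\E_\xi\prod_{i\in\text{group}}|\widehat\nu_i(\xi)|^{2R}\Bigr)^{1/(2R)}\le2^{-M\delta}\le n^{-\kappa}.\]
The left-hand side is the number of tuples of the box with sum $v$, divided by its weight $|P|$. This proves flatness.

For fixed $\mathcal I$ and $\mathcal A'$, the children of a node have disjoint boxes inside $P$. So the sizes of the boxes of all its children add up to at most $4^m|P|$. A node outputs at most $m^m$ boxes. The total weight is thus at most $\rho\,4^{m\rho}m^mn^m=O(n^m)$.
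\end{proof}

\begin{lemma}\label{lem:few}
The tree has $O(n^{M/2})$ nodes, and the algorithm outputs $O(n^{m-\kappa})$ integers.
\end{lemma}
\begin{proof}
A node has $O(2^{2(\rho+1)M\Lambda\delta})$ children, and the depth is $\rho$. By~\eqref{eq:par2}, there are $O(n^{M/2})$ nodes.

Fix a leaf, and let $C_\tau$ be the reference set of its ancestor of depth $\tau$. We claim that
\begin{equation}\label{eq:reference}
|J_{\tau-1}C_\tau|\le2^{(\tau-1)\Lambda^2M\delta}\qquad\text{for }1\le\tau\le\rho.
\end{equation}
For $\tau=1$, this holds because $q_1=1$ forces $C_1=\{0\}$. For the induction step, recall that $C_{\tau+1}=C_\tau+\sum_{i\in\mathcal I}(P_i-P_i)$, where the $P_i$ are fewer than $q_{\tau+1}\le M$ active sides at depth $\tau$. By~\eqref{eq:active} and~\eqref{eq:par1},
\[J_\tau C_{\tau+1}\subseteq\sum_{i\in\mathcal I}X_i+(J_\tau+2MJ_\tau^{c_\tau})C_\tau\subseteq\sum_{i\in\mathcal I}X_i+J_{\tau-1}C_\tau.\]
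The set $\sum_{i\in\mathcal I}X_i$ has at most $2^{q_{\tau+1}\Lambda R_\tau\delta}=2^{\Lambda^2M\delta}$ elements, which proves~\eqref{eq:reference}.

The sumset of the $2M$ active sides of the leaf lies in a translate of
\[\sum_{i\in\mathcal A}(P_i-P_i)\subseteq\sum_{i\in\mathcal A}X_i+4MJ_\rho^{c_\rho}C_\rho\subseteq\sum_{i\in\mathcal A}X_i+J_{\rho-1}C_\rho.\]
As $R_\rho=1$, its size is at most $2^{2M\Lambda\delta+(\rho-1)\Lambda^2M\delta}$, which is $O(n^{M/2})$ by~\eqref{eq:par2}. The other sides contribute a factor of at most $n^{m-2M}$. Summing over the leaves gives $O(n^{m-M})\le O(n^{m-\kappa})$ integers.
\end{proof}

\subsection{Time and Space Complexity}

The prime $p$ is found in time $n^{O(m)}$. A reference set is a sum of at most $m$ sets of the form $P_i-P_i$, whose sides $P_i$ are stored at the current node and its ancestors. So membership in it is tested in time $n^{O(m)}$ and logarithmic extra space.

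Membership in $rC$ is tested by trying all ways to write the element as a sum of an element of $\lfloor r/2\rfloor C$ and an element of $\lceil r/2\rceil C$, recursively. This takes $p^{O(\log 2r)}$ queries to $C$. Heaviness is then tested by enumerating $2R_\tau\le m$ elements.

A node makes $O(n)$ calls to Lemma~\ref{lem:extract}, each taking time $n^{O_\varepsilon(m\log m)}$. A leaf outputs the sum of a tuple if no lexicographically earlier tuple has the same sum, which takes time $n^{O(m)}$ in total. By Lemma~\ref{lem:few}, the overall time is $n^{O_\varepsilon(m\log m)}$.

For each node on the current path, we store a constant number of partitions of sets of size at most $n$. The space is therefore $\widetilde O(n)$. Together with Lemmas~\ref{lem:cover}--\ref{lem:few}, this proves Theorem~\ref{thm:decomposition}.

\section{Algorithm for Extracting a Structured Subset}\label{sec:extract}

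\extraction*

We fix $G,B,P,C,R,\delta,J$ as in the statement. The proof works with a random element $Y$ of $B$ and a random element $T$ of $G$ such that neither $T$ nor $T+Y$ reveals much about $Y$. We first build such a pair in which $T$ has small entropy modulo $C$. Then we improve it until the sum of $J^2$ copies of $T$ has small entropy modulo $C$ as well. Finally, we find a dense part of $B$ inside a reflected translate of $T$.

\subsection{Entropy Modulo a Reference Set}

For a $G$-valued random variable $X$ and an integer $r\ge0$, let
\[h_r(X)=\min_N\,\bigl(H(N+X)-H(N)\bigr),\]
where the \emph{noise} $N$ ranges over random variables with values in $rC$ that are independent of $X$. The minimum exists by compactness. This quantity is nonnegative, is nonincreasing in $r$, and does not change if $X$ is translated or negated.

If $X_z$ denotes $X$ conditioned on $Z=z$, we write
\[h_r(X\mid Z)=\E_{z\sim Z}\,h_r(X_z)\qquad\text{and}\qquad g_{r,j}(X\mid Z)=\E_{z\sim Z}\,h_r\bigl(X_z^{(j)}\bigr).\]
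Note that in $g_{r,j}$ all $j$ summands use the same value $z$.

\begin{lemma}\label{lem:calculus}
The following statements hold.
\begin{enumerate}
\item[(a)] $h_r(X\mid Z,Z')\le h_r(X\mid Z)$.
\item[(b)] If $X_1,X_2$ are independent, then $h_{2r}(X_1+X_2)+h_{2r}(X_1\mid X_1+X_2)\le h_r(X_1)+h_r(X_2)$.
\item[(c)] If $(X_1,Z_1),\dotsc,(X_j,Z_j)$ are independent copies of $(X,Z)$, then
\[g_{r,j}(X\mid Z)\le2h_r(X_1+\dotsb+X_j\mid Z_1,\dotsc,Z_j)\le2h_r(X^{(j)}).\]
\item[(d)] For every $r$, there is $r'\ge0$ with $r'+r\le Jr$ and $|(r'+r)C|\le2^\delta|r'C|$. Call a uniform element $N$ of $r'C$ an \emph{$r$-smooth} noise. For every $X$ independent of $N$, we have $H(N+X)-H(N)\le h_r(X)+\delta$. If $X$ takes values in $rC$, then $H(N+X)-H(N)\le\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For each value of $Z$, keep its optimal noise $N$ for all values of $Z'$. Conditioning on $Z'$ does not increase the entropy of $N+X$.

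(b) Take independent optimal noises $N_1,N_2$, and put $U_a=N_a+X_a$. By the chain rule, $h_r(X_1)+h_r(X_2)=H(U_1,U_2)-H(N_1,N_2)$ equals
\[\bigl[H(U_1+U_2)-H(N_1+N_2)\bigr]+\bigl[H(U_1\mid U_1+U_2)-H(N_1\mid N_1+N_2)\bigr].\]
The first bracket is at least $h_{2r}(X_1+X_2)$. In the second, use $H(U_1\mid U_1+U_2)\ge H(U_1\mid X_1+X_2,\,N_1+N_2)$. Given these two sums, $X_1$ and $N_1$ are still independent, and $N_1\in rC$. So the second bracket is at least $h_r(X_1\mid X_1+X_2)\ge h_{2r}(X_1\mid X_1+X_2)$.

(c) Condition on all $Z_a$. Let $N$ be an optimal noise for $X_1+\dotsb+X_j$, and let $h=h_r(X_1+\dotsb+X_j)$. Put $U_a=N+\sum_{b\ne a}X_b$ and $d_a=H(U_a+X_a)-H(U_a)$. By~\eqref{eq:kv}, $d_a\le H(N+X_1+\dotsb+X_a)-H(N+X_1+\dotsb+X_{a-1})$, so $\sum_ad_a\le h$. Again by~\eqref{eq:kv},
\[h_r(X_a^{(j)})\le H(U_a+X_a^{(j)})-H(N)\le H(U_a)+jd_a-H(N)\le h+jd_a.\]
Averaging over $a$ and over the values of the $Z_a$ gives the first inequality. The second follows from~(a).

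(d) The product of the ratios $|(i+1)rC|/|irC|$ over $0\le i<J$ is at most $|G|\le2^{J\delta}$. So one ratio is at most $2^\delta$; take $r'=ir$ for it. If $X\in rC$, then $N+X\in(r'+r)C$, which proves the last claim. For general $X$, let $N_0\in rC$ be an optimal noise independent of $N$. By~\eqref{eq:kv},
\[H(N+X)\le H(N+N_0+X)\le H(N+N_0)+h_r(X)\le H(N)+\delta+h_r(X).\qedhere\]
\end{proof}

\subsection{From a Heavy Set to a Link}

A \emph{link} is a pair of jointly distributed random variables $Y\in B$ and $T\in G$. Its \emph{deficiency} and \emph{dependence} are the nonnegative numbers
\[\dfc(Y,T)=\log|P|-H(Y),\qquad\dep(Y,T)=I(Y;T)+I(Y;T+Y).\]

\begin{lemma}\label{lem:start}
There is a link with $\dfc(Y,T)\le2\delta$, $\dep(Y,T)\le2\delta$, and $g_{J^3,1}(T\mid Y)\le2R\delta$.
\end{lemma}
\begin{proof}
Let $W=(W_1,\dotsc,W_{2R})$ be uniform among the tuples counted in Definition~\ref{def:heavy}. Then
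\begin{equation}\label{eq:W}
2R\log|P|-H(W)\le R\delta.
\end{equation}
Let $T_0$ be an $R$-smooth noise independent of $W$. Put $T_i=T_{i-1}+W_i$ for $i\le R$ and $T_i=T_{i-1}-W_i$ for $i>R$. Since $T_{2R}-T_0\in RC$, we have $H(T_{2R})-H(T_0)\le\delta$ and $T_{2R}\in JRC\subseteq J^2C$. Moreover,
\[H(W_i\mid T_{i-1})\ge H(W_i\mid W_{<i}),\qquad H(W_i\mid T_i)=H(W_i\mid T_{i-1})+H(T_{i-1})-H(T_i).\]
Summing over $i$ and using~\eqref{eq:W}, we get
\[\sum_{i=1}^{2R}\bigl(2\log|P|-H(W_i\mid T_{i-1})-H(W_i\mid T_i)\bigr)\le2R\delta+\delta.\]
Fix an $i$ whose term is at most $2\delta$. Let $Y=W_i$, and let $T=T_{i-1}$ if $i\le R$ and $T=T_i$ otherwise. Then $T$ and $T+Y$ are $T_{i-1}$ and $T_i$ in some order. So the term equals $2\dfc(Y,T)+\dep(Y,T)$, which gives the first two bounds.

For the third, write $T=T_a$, and let $N$ be an independent $J^2$-smooth noise; it takes values in $J^3C$. Given $W_{>a}$, the variables $T_a$ and $T_{2R}$ differ by a constant. Hence
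\[H(N+T_a)\le H(N+T_{2R}\mid W_{>a})+I(W_{\le a};W_{>a})\le H(N)+\delta+R\delta,\]
by Lemma~\ref{lem:calculus}(d) and~\eqref{eq:W}. Thus $g_{J^3,1}(T\mid Y)\le h_{J^3}(T)\le2R\delta$.
\end{proof}

\subsection{Polarizing a Link}

The next lemma is the core of the proof. It multiplies the number of summands by $2^\lambda$, while the dependence and the entropy bound grow only by a factor polynomial in $\lambda$.

\begin{lemma}\label{lem:polar}
Let $\lambda\ge30$ be an integer, $\ell=20\lambda^3$, and $Q=1600\ell^2$. Let $\eta,D>0$, and suppose that a link satisfies
\[\dfc(Y,T)\le2^\ell\eta,\qquad\dep(Y,T)\le\eta,\qquad g_{r,j}(T\mid Y)\le D.\]
Then there is a link that satisfies the same inequalities with $(\eta,D,r,j)$ replaced by $(Q\eta,\,QD,\,2^{\ell+\lambda}r,\,2^\lambda j)$.
\end{lemma}
\begin{proof}
For a word $\sigma\in\{+,-\}^s$, we define a linear form $L_\sigma$ and a tuple $Z_\sigma$ of linear forms in $2^s$ variables. For the empty word, $L_\emptyset(x)=x$ and $Z_\emptyset$ is empty. If $x,x'$ are two vectors of $2^s$ variables, let
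\begin{align*}
L_{\sigma+}(x,x')&=L_\sigma(x)+L_\sigma(x'),&Z_{\sigma+}(x,x')&=\bigl(Z_\sigma(x),Z_\sigma(x')\bigr),\\
L_{\sigma-}(x,x')&=L_\sigma(x),&Z_{\sigma-}(x,x')&=\bigl(Z_\sigma(x),Z_\sigma(x'),L_\sigma(x)+L_\sigma(x')\bigr).
\end{align*}
All coefficients are $0$ or $1$, so these forms can be evaluated both in $G$ and in $\Z$. Below, $\mathbf T,\mathbf T^1,\mathbf T^2,\dotsc$ are vectors of $2^s$ copies of $T$, where all copies are conditionally independent given $Y$. The new link will be obtained from $L_\sigma(\mathbf T)$ by fixing $Z_\sigma(\mathbf T)$, after shifting both by suitable multiples of $Y$.

\paragraph{Step 1: Three quantities on the tree of words.}
Let $\mathbf t$ be uniform in $\{0,1\}^{2^s}\subseteq\Z^{2^s}$, and put $\theta_\sigma=H(L_\sigma(\mathbf t)\mid Z_\sigma(\mathbf t))$. The chain rule and the bound $0\le L_\sigma(\mathbf t)\le2^s$ give
\begin{equation}\label{eq:theta}
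\theta_\emptyset=1,\qquad\theta_{\sigma+}+\theta_{\sigma-}=2\theta_\sigma,\qquad\theta_\sigma\le s+1.
\end{equation}

Next, let $\eta_\sigma$ be the average, over all fixed vectors $\mathbf t\in\{0,1\}^{2^s}$, of
\[I\bigl(Y;L_\sigma(\mathbf T+\mathbf tY)\bigm|Z_\sigma(\mathbf T+\mathbf tY)\bigr).\]
If pairs $(X_1,Z_1)$ and $(X_2,Z_2)$ are conditionally independent given $Y$, then
\begin{align*}
I(Y;X_1+X_2\mid Z_1,Z_2)+I(Y;X_1\mid Z_1,Z_2,X_1+X_2)&=I(Y;X_1,X_2\mid Z_1,Z_2)\\
&\le I(Y;X_1\mid Z_1)+I(Y;X_2\mid Z_2).
\end{align*}
Therefore,
\begin{equation}\label{eq:eta}
\eta_\emptyset\le\eta/2,\qquad\eta_{\sigma+}+\eta_{\sigma-}\le2\eta_\sigma.
\end{equation}

Finally, for an integer $a\ge0$, let
\[f_{\sigma,a}=1+\frac1D\,h_{2^{s+a}r}\Bigl(\sum_{b\le2^aj}L_\sigma(\mathbf T^b)\Bigm|Y,\ \bigl(Z_\sigma(\mathbf T^b)\bigr)_{b\le2^aj}\Bigr).\]
We claim that
\begin{equation}\label{eq:f}
f_{\emptyset,0}\le2,\qquad f_{\sigma+,a}=f_{\sigma,a+1},\qquad f_{\sigma+,a}+f_{\sigma-,a}\le2f_{\sigma,a}.
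\end{equation}
The first two relations follow from the hypothesis and the definitions. For the third, cut each of the $2^aj$ vectors of length $2^{s+1}$ into halves. Condition on $Y$ and on the values of $Z_\sigma$ on all halves. Let $X_1$ be the sum of $L_\sigma$ over the first halves, and let $X_2$ be the sum over the second halves. These are conditionally independent, so Lemma~\ref{lem:calculus}(b) applies. The values of $Z_{\sigma-}$ determine $X_1+X_2$, so by Lemma~\ref{lem:calculus}(a) conditioning on them can only decrease the second term in~(b). Averaging proves the claim.

\paragraph{Step 2: Choosing a word.}
Call $\sigma$ \emph{stable} if $f_{\sigma,\lambda}\le2f_{\sigma,0}$. Put
\[\Pi_\sigma=\prod_{a=0}^{\lambda-1}f_{\sigma,a}^{1/(2\lambda)}\ge1.\]
By~\eqref{eq:f}, $f_{\emptyset,a}\le2^{a+1}$, so $\Pi_\emptyset\le2^{\lambda/2}$.

Suppose that $\sigma$ is not stable, and let $y_a=f_{\sigma,a+1}/f_{\sigma,a}\in(0,2)$ for $0\le a<\lambda$. Then $\sum_a(y_a-1)\ge\sum_a\ln y_a>\ln2$, and hence $\sum_a(y_a-1)^2\ge(\ln2)^2/\lambda$. Use~\eqref{eq:f}, the AM--GM inequality, and the bound $(\sqrt y+\sqrt{2-y})/2\le1-(y-1)^2/8$ to get
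\begin{equation}\label{eq:Pi}
\frac{\Pi_{\sigma+}+\Pi_{\sigma-}}{2\Pi_\sigma}\le\frac1\lambda\sum_a\frac{\sqrt{y_a}+\sqrt{2-y_a}}2\le1-\frac{(\ln2)^2}{8\lambda^2}\le e^{-1/(20\lambda^2)}.
\end{equation}

For a word $\sigma$ of length $s$, define the potential
\[\Xi_\sigma=\theta_\sigma-\frac{\eta_\sigma}{2\eta}-\frac{f_{\sigma,0}}8-\frac{e^{s/(20\lambda^2)}\,\Pi_\sigma}{4\cdot2^{\lambda/2}}.\]
We have $\Xi_\emptyset\ge1/4$. By~\eqref{eq:theta}--\eqref{eq:Pi}, if $\sigma$ is not stable, then $\Xi_{\sigma+}+\Xi_{\sigma-}\ge2\Xi_\sigma$. So, starting from the empty word, we can append letters without decreasing the potential until the word is stable. This happens before the length reaches $\ell$, since a word of length $\ell$ has potential at most $\ell+1-e^\lambda2^{-\lambda/2}/4<0$.

Fix the resulting stable word $\sigma$, of length $s<\ell$. From $\Xi_\sigma\ge1/4$ and $\theta_\sigma\le\ell$, we obtain
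\begin{equation}\label{eq:sigma}
\theta_\sigma\ge1/4,\qquad\eta_\sigma\le2\ell\eta,\qquad f_{\sigma,\lambda}\le2f_{\sigma,0}\le16\ell.
\end{equation}

\paragraph{Step 3: Choosing two adjacent shifts.}
Let $\pi(w,v)=\Pr[Z_\sigma(\mathbf t)=w,\ L_\sigma(\mathbf t)=v]$. For each $w$, the sequence $v\mapsto\pi(w,v)$ is log-concave with no internal zeros. This follows by induction on the word. Up to scaling, the letter $+$ takes the convolution of two such sequences, and the letter $-$ takes the pointwise product of one with a shifted reflection of the other. Both operations preserve the property (see~\cite{Hog74} for convolution).

In particular, these sequences are unimodal, and so
\[\gamma\coloneqq\sum_{w,v}\min\{\pi(w,v),\pi(w,v+1)\}=1-\sum_w\max_v\pi(w,v).\]
This is the error probability of the best guess of $L_\sigma(\mathbf t)$ from $Z_\sigma(\mathbf t)$. Fano's inequality, with the binary entropy of $\gamma$ bounded by $2\sqrt\gamma$, gives $1/4\le\theta_\sigma\le2\sqrt\gamma+\gamma\ell$. Hence $\gamma\ge1/(100\ell)$.

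Put $\eta(w,v)=I(Y;L_\sigma(\mathbf T)+vY\mid Z_\sigma(\mathbf T)+wY)$. By linearity, $\eta_\sigma=\sum_{w,v}\pi(w,v)\eta(w,v)$. Consequently,
\[\sum_{w,v}\min\{\pi(w,v),\pi(w,v+1)\}\bigl(\eta(w,v)+\eta(w,v+1)\bigr)\le2\eta_\sigma.\]
So there is a pair $(w,v)$ with $\pi(w,v)>0$ and
\begin{equation}\label{eq:adjacent}
\eta(w,v)+\eta(w,v+1)\le2\eta_\sigma/\gamma\le400\ell^2\eta.
\end{equation}

\paragraph{Step 4: The new link.}
Let $U=L_\sigma(\mathbf T)+vY$ and $Z=Z_\sigma(\mathbf T)+wY$. For each value $z$, consider the link $(Y,U)$ conditioned on $Z=z$. We bound its three parameters on average over $z$.

By~\eqref{eq:adjacent}, the average dependence is at most $400\ell^2\eta$.

For some fixed $\mathbf t\in\{0,1\}^{2^s}$, we have $Z=Z_\sigma(\mathbf T+\mathbf tY)$. By conditional independence, $I(Y;Z)\le\sum_aI(Y;T+t_aY)\le2^\ell\eta$. So the average deficiency is $\dfc(Y,T)+I(Y;Z)\le2^{\ell+1}\eta$.

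Given $Y$, the pair $(U,Z)$ is a translate of $(L_\sigma(\mathbf T),Z_\sigma(\mathbf T))$. Applying Lemma~\ref{lem:calculus}(c) for each value of $Y$, and then~\eqref{eq:sigma}, we get
\[g_{2^{\ell+\lambda}r,\,2^\lambda j}(U\mid Y,Z)\le2Df_{\sigma,\lambda}\le32\ell D.\]

By Markov's inequality, for some $z$ all three parameters are at most four times these bounds. This link has dependence at most $Q\eta$, deficiency at most $2^{\ell+3}\eta\le2^\ell Q\eta$, and third parameter at most $128\ell D\le QD$.
\end{proof}

\subsection{From a Link to a Subset}

We now prove the existence part of Lemma~\ref{lem:extract}. In the rest of the paper, constants hidden in $O(\cdot)$ depend only on $\beta$, unless stated otherwise.

Choose $\lambda\ge30$ so large that $2\log Q\le\beta\lambda$; this is possible because $Q$ is polynomial in $\lambda$. Start from Lemma~\ref{lem:start} and apply Lemma~\ref{lem:polar} $i=\lceil2\log J/\lambda\rceil$ times. Since $Q^i\le QJ^\beta$, we obtain a link with
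\[\dfc(Y,T)+\dep(Y,T)=O(J^\beta\delta),\qquad g_{r,j}(T\mid Y)=O(J^\beta R\delta),\]
where $j=2^{\lambda i}\ge J^2$ and $r=2^{(\ell+\lambda)i}J^3=J^{O(1)}$.

\paragraph{A distribution on $B$.}
Let $Y'$ be a copy of $Y$ that is conditionally independent of $Y$ given $T$, and let $U=T+Y'$. Then $I(Y;Y'\mid U)\le I(Y;Y',T)=I(Y;T)$, and $H(Y'\mid U)=H(Y)-I(Y;T+Y)$. Therefore,
\[\log|P|-H(Y'\mid Y,U)\le\dfc(Y,T)+\dep(Y,T).\]
Given $U$, the variable $Y'=U-T$ is a translate of $-T$. So Lemma~\ref{lem:calculus}(c), applied for each value of $Y$, gives
\[g_{r,j}(Y'\mid Y,U)=g_{r,j}(T\mid Y,U)\le2g_{r,j}(T\mid Y).\]
By Markov's inequality, we can fix values of $Y$ and $U$ such that $Y'$ conditioned on them, which we denote by $X$, satisfies
\begin{equation}\label{eq:X}
H(X)\ge\log|P|-O(J^\beta\delta),\qquad E\coloneqq h_r(X^{(j)})+\delta=O(J^\beta R\delta).
\end{equation}

\paragraph{Selecting the subset.}
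Let $N$ be an $r$-smooth noise independent of everything else, and put $F(a)=H(N+X^{(a)})-H(N)$. The function $F$ is nondecreasing and concave with $F(0)=0$. By Lemma~\ref{lem:calculus}(d), $F(J^2)\le F(j)\le E$.

Let $V=N+X^{(J)}$. For $b$ in the support of $X$, let $d(b)=\KL(V+b\,\|\,V+X)$, where $X$ is independent of $V$. By~\eqref{eq:kl} and concavity,
\[\E\,d(X)=F(J+1)-F(J)\le F(J)/J\le E/J.\]
Let $S$ be any subset of the support of $X$ with
\begin{equation}\label{eq:S}
\{b\colon d(b)\le2E/J\}\subseteq S\subseteq\{b\colon d(b)\le3E/J\}.
\end{equation}
By Markov's inequality, $\Pr[X\in S]\ge1/2$. Hence $H(X)\le1+\frac12\log|S|+\frac12\log|P|$, and~\eqref{eq:X} gives
\begin{equation}\label{eq:size}
|S|\ge2^{-O(J^\beta\delta)}|P|.
\end{equation}

\paragraph{Bounding its sumset.}
Divergence is additive over independent coordinates and does not increase when the coordinates are summed. So every $x\in JS$ satisfies
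\[\KL\bigl(V^{(J)}+x\,\|\,(V+X)^{(J)}\bigr)\le3E.\]
The variable $N^{(J)}$ takes values in $r_1C$, where $r_1=J^2r$. Let $S_0\subseteq JS$ be maximal such that the translates $x+r_1C$, $x\in S_0$, are disjoint. Let $W$ be an independent uniform element of $S_0$. Then $N^{(J)}+W$ determines $W$. Since $V^{(J)}=N^{(J)}+X^{(J^2)}$, inequalities~\eqref{eq:kv} and~\eqref{eq:kl} give
\begin{align*}
\log|S_0|&=H(N^{(J)}+W)-H(N^{(J)})\\
&\le\bigl[H(V^{(J)}+W)-H(V^{(J)})\bigr]+\bigl[H(V^{(J)})-H(N^{(J)})\bigr]\le3E+F(J^2)\le4E.
\end{align*}
By~\eqref{eq:ruzsa}, $JS\subseteq S_0+2r_1C$, and thus $J(S-S)\subseteq S_0-S_0+4r_1C$. Lemma~\ref{lem:calculus}(d) provides $r_2\le4Jr_1=J^{O(1)}$ with $|(r_2+4r_1)C|\le2^\delta|r_2C|$. It follows that
\[|J(S-S)+r_2C|\le2^{8E+\delta}|r_2C|=2^{O(J^\beta R\delta)}|r_2C|.\]
Together with~\eqref{eq:size}, this proves the existence of $S$ for a large enough $c=c(\beta)$.

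\subsection{Time and Space Complexity}

It remains to find $S$ when $G=\Z_p$ and $J$ is fixed. The optimal noises in the definition of $h_r$ were used only in the analysis. The distributions of $X$ and $V$ are determined by the following \emph{description}:
\begin{itemize}
\item the index $i$ and the radius of $T_0$ in Lemma~\ref{lem:start};
\item for each of the $O(\log J)$ applications of Lemma~\ref{lem:polar}, the word $\sigma$, the pair $(w,v)$, and the value $z$, which consists of fewer than $2^\ell$ elements of $G$;
\item the fixed values of $Y$ and $U$, and the radius of the last noise $N$.
\end{itemize}
Up to a factor depending on $J$, there are $p^{O(\log J)}$ descriptions. The algorithm tries all of them, skipping those that condition on an event of probability zero.

Given a description, every probability is recomputed from scratch when it is needed. A convolution of $J^{O(1)}$ functions on $G$, or membership in a sum of $J^{O(1)}$ sets, is evaluated at a point by recursive halving, with $p^{O(\log J)}$ evaluations of the individual terms. This handles the sets $rC$ and the link of Lemma~\ref{lem:start}, whose probabilities are ratios of sums of products of convolutions of indicator functions.

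A probability of the link produced by Lemma~\ref{lem:polar} is obtained by summing over the at most $p^{2^\ell}$ values of $\mathbf T$ and normalizing. This takes $p^{O(1)}$ evaluations of probabilities of the previous link. The same holds for passing from the last link to $X$, and $V$ is again a convolution. The recursion has depth $O(\log J)$. So one probability takes time $p^{O(\log J)}$ and a number of variables that depends only on $J$ and $\beta$.

These computations only add, multiply, and divide nonnegative numbers, and they form a formula of size $p^{O(\log J)}$. Floating-point numbers of $\log^{O(1)}p$ bits therefore suffice to recognize zeros exactly and to compute an approximation $\widetilde d(b)$ of $d(b)$ with error at most $1/(2J)$.

For each description and each $b_0$ in the support of $X$, the algorithm stores the set $S=\{b\colon\widetilde d(b)\le\widetilde d(b_0)\}$. It then checks the two inequalities of Lemma~\ref{lem:extract} exactly, for all $r\le J^c$, by counting elements of $G$. It returns the first set that passes. Since $E\ge1$, for the right description the set $\{b\colon\widetilde d(b)\le2E/J+1/(2J)\}$ satisfies~\eqref{eq:S}, and it is among the sets tried. So the search succeeds. It takes time $p^{O(\log J)}$, up to a factor depending on $J$, and space $|P|\log^{O(1)}p$. This completes the proof of Lemma~\ref{lem:extract}, and hence of Theorems~\ref{thm:decomposition} and~\ref{thm:main}.

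\end{document}
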